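\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\ve}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\Sph}{\mathrm S^{d-1}}

\title[The Lorentz gas in a force field and the Berry--Tabor conjecture]{The periodic Lorentz gas in a generic force field and the Berry--Tabor conjecture for surfaces of revolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The number of lattice points in a long, thin, straight tube is not Poisson distributed, and for this reason the periodic Lorentz gas does not obey the linear Boltzmann equation. We show that a generic smooth bending of the tube restores the Poisson law. After almost every perturbation of the external potential by an arbitrarily small smooth random series, the Boltzmann--Grad limit of the periodic Lorentz gas is the linear Boltzmann equation, in every dimension $d\ge2$. We also prove the Poisson law for lattice points near the dilates of almost every smooth or analytic curve. This yields the Berry--Tabor conjecture for almost every convex surface of revolution: the desymmetrized Laplace spectrum converges locally to a Poisson process, and its gap distribution is exponential.
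\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The periodic Lorentz gas}\label{sec:lorentz}

In a Lorentz gas, independent point particles bounce off a fixed array of balls. If the array is a Poisson sample, the limit of small balls is governed by the linear Boltzmann equation, as was shown by Gallavotti \cite{Ga}, Spohn \cite{Sp}, and Boldrighini, Bunimovich and Sinai \cite{BBS}. For a lattice the equation fails \cite{Go}. Marklof and Str\"ombergsson found the correct limit \cite{MS1,MS2}. Its free path length is not exponential, and the particle remembers its previous collision.

Their method needs straight flights. A straight tube is a linear image of a fixed cylinder, so the problem can be moved to the space of lattices. An external force bends the tube and removes this structure, and the Lorentz gas in a force field is among the open questions in \cite{MS3}. Results with a force are known for random scatterers \cite{BMHH,DR}. On a lattice, the Boltzmann equation has been derived after deleting most scatterers at random \cite{CPR}; see also \cite{LM} on loss of memory for polyhedral scatterers. Here we keep the lattice and the spherical scatterers, and determine the limit for a generic static force.

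Let $d\ge2$, and let $\cP\subset\R^d$ be a lattice of covolume one. More generally, $\cP$ may be any uniformly discrete set such that $\#(\cP\cap Q)/\operatorname{vol}Q\to1$, uniformly over cubes $Q$ whose side tends to infinity. The scatterers are the balls of radius $r$ with centres in $\ve\cP$, where
\[
\ve^d=r^{d-1}.
\]
These are the macroscopic coordinates of \cite{MS1}. Let $U$ belong to the space $C_b^\infty(\R^d)$ of functions that are bounded together with each of their derivatives. The state $Z(t)=(q(t),v(t))$ evolves by $\dot q=v$, $\dot v=-\nabla U(q)$, with elastic reflections at the scatterers. Let $t_1<t_2<\dots$ be the collision times, and let $w_i\in\Sph$ be the outer normal of the scatterer at the $i$th point of impact. Put
\[
\Theta_n=(Z(0);\,t_1,w_1;\dots;t_n,w_n).
\]
Initial points inside a scatterer have vanishing probability as $r\to0$ and are discarded.

The \emph{Boltzmann process} follows the same differential equation and jumps from $v$ to $v-2(v\cdot w)w$ at rate $(v\cdot w)_-\,dw$, where $x_-=\max(-x,0)$. It defines $\Theta_n$ in the same way. Its density solves
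\begin{equation}\label{boltz}
\partial_tf+v\cdot\nabla_qf-\nabla U\cdot\nabla_vf
=\int_{\Sph}\bigl[f(q,v-2(v\cdot w)w)-f(q,v)\bigr](v\cdot w)_-\,dw .
\end{equation}

To specify a generic potential, fix a smooth radial function $\chi\ge0$ supported in the unit ball, with $\chi(0)>0$. Put $b(y)=y\chi(y/L)$, where $L$ is a large constant depending only on $d$ and $\chi$. For $a>0$ define
\begin{equation}\label{V}
V_\omega(q)=\sum_{k\ge1}a_k\sum_{j\in\Z^d}\omega_{k,j}\cdot b(2^kq-j),\qquad a_k=a\,2^{-k^2}.
\end{equation}
The $\omega_{k,j}\in\R^d$ are independent, with a common smooth density of compact support. Each derivative of $V_\omega$ is $O(a)$, uniformly in $q$ and $\omega$.

\begin{thm}\label{thmL}
Fix $\cP$, $U_0\in C_b^\infty(\R^d)$ and $a>0$. For almost every $\omega$, the potential $U=U_0+V_\omega$ has the following property. For every absolutely continuous law of $Z(0)$ and every $n$, the law of $\Theta_n$ converges weakly, as $r\to0$, to its law under the Boltzmann process. In particular, the law of $Z(t)$ converges to the solution of \eqref{boltz}, and the free path length is exponential in the limit.
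\end{thm}

The potential is chosen once and does not depend on $r$. In the limit statement, only the initial condition is random. Taking $U_0=0$ and $a$ small, we see that the limit law of \cite{MS1} is unstable under arbitrarily small smooth forces.

\subsection{Related lattice point problems}\label{sec:lattice}

The best known problem on lattice points in thin curved sets comes from spectral theory. Let $\lambda_1\le\lambda_2\le\dots$ be a sequence of density $D>0$, that is, $\#\{\lambda_j\le E\}\sim DE$. We say that it has \emph{Poisson statistics} if, for $E$ uniformly distributed in $[0,X]$, the point process $\{\lambda_j-E\}$ converges in law to the Poisson process of intensity $D$ as $X\to\infty$. This implies
\begin{equation}\label{gap}
\lim_{N\to\infty}\frac{\#\{j\le N: D(\lambda_{j+1}-\lambda_j)\ge s\}}N=e^{-s}\qquad(s\ge0).
\end{equation}
Indeed, the probability of an empty interval of length $s$ is $X^{-1}\sum_{\lambda_j\le X}(\lambda_{j+1}-\lambda_j-s)_++o(1)$, and a convergent sequence of convex functions with smooth limit can be differentiated.

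Berry and Tabor \cite{BT} conjectured in 1977 that the eigenvalues of a generic integrable system have Poisson statistics. To leading order, these eigenvalues are the squared dilation factors at which a fixed curve passes through a lattice point. Sinai \cite{Si}, Major \cite{Maj} and Minami \cite{Mi1} proved the Poisson law for certain random curves. Their curves are not twice differentiable, and so do not come from smooth systems.

For smooth systems, the known results concern correlation functions of low order. Pair correlations were obtained by Sarnak \cite{Sa} and by Eskin, Margulis and Mozes \cite{EMM} for flat tori, by Marklof \cite{Mar} for inhomogeneous forms, and by Zelditch \cite{Ze} for quantum maps. VanderKam \cite{Va} treated finitely many correlations on tori of high dimension. As far as we know, \eqref{gap} has not been proved for the Laplacian of any compact manifold.

By a \emph{random series} on a compact interval $I$ we mean
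\[
f=f_0+\sum_{j\ge1}\xi_j\varphi_j,\qquad f_0,\varphi_j\in C^\infty(I),
\]
where the $\varphi_j$ span a dense subspace of $C^\infty(I)$, the $\xi_j$ are independent with absolutely continuous laws, and the series converges almost surely in $C^\infty(I)$. The terms may decay arbitrarily fast. For example, $f$ may be a Gaussian entire function.

Call $A\in C^\infty[0,1]$ \emph{star-shaped} if $A(c)-cA'(c)>0$ for all $c$. For each $(m,l)\in\Z^2$ with $m\ge1$ in the sector spanned by the graph of $A$, there is a unique $R\ge m$ with $l=RA(m/R)$. Put $\lambda_{m,l}=R^2$.

\begin{thm}\label{thmC}
Let $A$ be a random series on $[0,1]$. Almost surely on the event that $A$ is star-shaped, the numbers $\lambda_{m,l}$ have Poisson statistics.
\end{thm}

Now consider the metrics of revolution $e^{u(z)}g_0$ on the sphere, where $g_0$ is the round metric, $z$ is the height and $u\in C^\infty[-1,1]$. With $z=\tanh s$, such a metric becomes
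\begin{equation}\label{W}
W(s)(ds^2+d\theta^2),\qquad W(s)=e^{u(\tanh s)}\cosh^{-2}s .
\end{equation}
It is called \emph{simple} if $W$ has exactly one critical point and this is a nondegenerate maximum. This is an open condition on $u$, and it holds whenever the curvature is positive. The spectra of simple surfaces were studied by Colin de Verdi\`ere \cite{CdV1} and Bleher \cite{Bl}.

The Laplace eigenfunctions have the form $\psi(s)e^{im\theta}$, and $m$ and $-m$ give the same eigenvalues. The \emph{desymmetrized spectrum} consists of the eigenvalues with $m\ge1$. By Weyl's law it has density $D=\operatorname{Area}/8\pi$.

\begin{thm}\label{thmBT}
Let $u$ be a random series on $[-1,1]$. Almost surely on the event that $e^ug_0$ is simple, its desymmetrized spectrum has Poisson statistics. In particular, the gap distribution is given by \eqref{gap}.
\end{thm}

Since $f_0$ is arbitrary, the metrics with Poisson statistics are prevalent among the simple ones, in the sense of \cite{HSY}. They include a dense set of real analytic metrics.

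\begin{remark}
Some genericity is necessary in these theorems, as the cases $U=0$, a linear $A$ and the round sphere show. Our proofs use infinitely many parameters. They do not decide any individual example, such as a constant force or an ellipsoid, and they do not apply to flat tori.
\end{remark}

\subsection{Outline of the paper}

A smooth curve is rigid on short scales, so the joint law of many nearby lattice points is out of reach. For convergence in distribution this law is not needed. Well separated points are made independent by a smooth perturbation, and a two-point estimate shows that nearby points rarely occur together. This division of labour is familiar from Minami's work on the Anderson model \cite{Mi2}. The passage from variance bounds to almost sure statements follows the pattern of \cite{Sa,RZ}.

Section \ref{sec:thin} proves a lattice point theorem for families of curves with finitely many parameters. Section \ref{sec:rev} checks its hypotheses for surfaces of revolution. Section \ref{sec:gas} contains the estimates for the Lorentz gas, and can be read independently. The three theorems are proved in Section \ref{sec:proofs}.

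\section{Lattice points in thin sets}\label{sec:thin}

\subsection{Basic set-up}

Let $J\subset(0,\infty)$ be a compact interval, $O\subset\R^K$ an open set and $\kappa\in\R$. Let $A$ and $B$ be smooth functions of $(c,\xi)\in J\times O$, and assume
\[
\alpha:=\tfrac12(A-c\,\partial_cA)>0 .
\]
The parameter $\xi$ is usually omitted from the notation. Fix $g\in C_c^\infty(\R)$ with $0\le g\le1$. For large $R$ and integers $m\in RJ$, put $c=m/R$ and
\begin{equation}\label{xm}
\Phi_m(R)=RA(c)+\frac{B(c)}R-\kappa,\qquad
x_m(R)=\sum_{l\in\Z}g\Bigl(\frac{R\,(l-\Phi_m(R))}{\alpha(c)}\Bigr).
\end{equation}
At most one term of the sum is nonzero, so $0\le x_m\le1$. Set
\[
G(R)=\prod_{m\in RJ}(1-x_m(R)),\qquad D_J=\int_J\alpha\,dc,\qquad\gamma=D_J\int_\R g .
\]

We write $A[c_1,\dots,c_j]$ for divided differences in $c$, with repeated nodes allowed. The family is \emph{$p$-nondegenerate} if the vectors
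\[
\nabla_\xi A[c_1],\quad\nabla_\xi A[c_1,c_2],\quad\dots,\quad\nabla_\xi A[c_1,\dots,c_p]
\]
are linearly independent for all $\xi\in O$ and $c_1,\dots,c_p\in J$.

\begin{thm}\label{thmThin}
Let $k\ge1$. If the family is $2k$-nondegenerate, then for almost every $\xi\in O$,
\begin{equation}\label{thin}
\limsup_{X\to\infty}\Bigl|\frac1X\int_0^XG(\sqrt E)\,dE-e^{-\gamma}\Bigr|\le\frac{2\gamma^k}{k!}.
\end{equation}
\end{thm}

For the proof, fix $\rho\in C_c^\infty(O)$ with $\rho\ge0$. For large $X$ put
\[
\eta=\frac1{30k^2},\qquad\sigma=X^{-\eta},\qquad Y=X^{6k\eta}.
\]
We write $\langle\cdot\rangle$ for the average over $R\in[X,2X]$ with respect to $2R\,dR/(3X^2)$. Implied constants are independent of $X$.

\subsection{Resonances}

By Poisson summation, with $e(x)=e^{2\pi ix}$,
\begin{equation}\label{fourier}
x_m(R)=\sum_{\nu\in\Z}\frac{\alpha(c)}R\,\widehat g\Bigl(\frac{\alpha(c)\nu}R\Bigr)e(-\nu\Phi_m(R)).
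\end{equation}
For $R\in[X,2X]$, the coefficients and all their $\xi$-derivatives are $O(X^{-1}(1+|\nu|/X)^{-N})$ on $\operatorname{supp}\rho$, for every $N$.

Take $p\le2k$, numbers $R_1,\dots,R_p\in[X,2X]$ and integers $m_i\in R_iJ$. Put $c_i=m_i/R_i$. Inserting \eqref{fourier}, we write
\[
\int\prod_{i=1}^px_{m_i}(R_i)\,\rho\,d\xi=\sum_{\nu\in\Z^p}I(\nu),\qquad I(\nu)=O(X^{-p}).
\]

\begin{lem}\label{lemRes}
There is a set of \emph{resonant} $\nu$, outside which $\sum|I(\nu)|=O(X^{-N})$ for every $N$. A resonant $\nu$ satisfies $\max|\nu_i|\le X^{1+\eta}$ and has the following properties.
\begin{enumerate}
\item[(i)] If $c_i$ is at distance at least $\sigma/4$ from all other nodes, then $\nu_i=0$.
\item[(ii)] If $c_i$ and $c_j$, with $i\ne j$, are both at distance at least $\sigma/4$ from the remaining nodes, then
\[
|\nu_i|R_i\,|c_i-c_j|\le Y,\qquad|\nu_iR_i+\nu_jR_j|\le Y .
\]
\end{enumerate}
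\end{lem}

\begin{proof}
Frequencies larger than $X^{1+\eta}$ are negligible, by the decay of the coefficients. Put $\mu_i=\nu_iR_i$. By Newton's interpolation formula there is a vector $\beta\in\R^p$, depending only on the $\mu_i$ and $c_i$, such that
\begin{equation}\label{newton}
\sum_i\mu_iF(c_i)=\sum_j\beta_jF[c_1,\dots,c_j]
\end{equation}
for every smooth $F$. Call $\nu$ resonant if $\max|\nu_i|\le X^{1+\eta}$ and $|\beta|\le X^{2\eta}$.

Up to its sign and an additive constant, the phase in $I(\nu)$ is
\[
\sum_j\beta_jA[c_1,\dots,c_j]+\sum_i\frac{\nu_i}{R_i}B(c_i).
\]
By nondegeneracy and compactness, the first sum has $\xi$-gradient of size $\gg|\beta|$ on $\operatorname{supp}\rho$. All its $\xi$-derivatives are $O(|\beta|)$. Those of the second sum are $O(X^\eta)$. If $|\beta|>X^{2\eta}$, repeated integration by parts therefore gives $I(\nu)=O(X^{-N})$. This proves the first claim.

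For resonant $\nu$, \eqref{newton} shows that $\sum\mu_iF(c_i)=O(X^{2\eta})$ for every polynomial $F$ with bounded degree and coefficients. For (i), take $F=\prod_{j\ne i}(c-c_j)$. Then $|\nu_i|X\sigma^{p-1}\ll X^{2\eta}$, so $\nu_i=0$.

For (ii), let $Q=\prod_{h\ne i,j}(c-c_h)$. The choice $F=(c-c_j)Q$ gives $|\mu_i||c_i-c_j|\ll X^{p\eta}$. The choice $F=Q$ then gives
\[
|\mu_i+\mu_j|\,|Q(c_j)|\ll X^{2\eta}+|\mu_i||c_i-c_j|\ll X^{p\eta},
\]
so $|\mu_i+\mu_j|\ll X^{2p\eta}$. Both bounds are less than $Y$ for large $X$.
\end{proof}

\subsection{Separated points}

A set of integers in $RJ$ is \emph{separated} if its mutual distances are at least $\sigma R$. Let $S_j(R)$ be the sum of $x_{m_1}(R)\cdots x_{m_j}(R)$ over all separated sets of $j$ elements, and let $S_0=1$. Let $S_j^0$ be the same sum with each $x_m$ replaced by its term $\nu=0$ in \eqref{fourier}. This is a Riemann sum, and $\sigma\to0$, so
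\begin{equation}\label{main}
S_j^0(R)\to\gamma^j/j!\qquad\text{uniformly for }R\in[X,2X].
\end{equation}

\begin{lem}\label{lemVar}
For $1\le j\le k$ we have $\int\langle S_j-S_j^0\rangle^2\rho\,d\xi\ll X^{-1/2}$.
\end{lem}

\begin{proof}
Fix $R,R'\in[X,2X]$ and expand
\begin{equation}\label{cov}
\int(S_j-S_j^0)(R)\,(S_j-S_j^0)(R')\,\rho\,d\xi .
\end{equation}
We obtain a sum of terms $I(\nu)$ with $p=2j$ and $\nu\ne0$, taken over pairs of separated sets.

Match a node $m/R$ of the first set with a node $m'/R'$ of the second if their distance is less than $\sigma/4$. Each node has at most one partner. Lemma \ref{lemRes}(i) applies to the unmatched nodes, and (ii) applies to the matched pairs. So in a resonant term the nonzero frequencies come in matched pairs $(\nu,\nu')$, and each such pair satisfies
\begin{equation}\label{pair}
0<|\nu|\le X^{1+\eta},\qquad|\nu R+\nu'R'|\le Y,\qquad|m/R-m'/R'|\le Y/X .
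\end{equation}

Let $n=n(R,R')$ be the number of $(\nu,\nu')\in\Z^2$ satisfying the first two conditions. The third has $O(XY)$ solutions $(m,m')$. A node with frequency zero can be chosen in $O(X)$ ways. Since $I(\nu)=O(X^{-2j})$, the integral \eqref{cov} is
\[
\ll X^{-N}+\sum_{h=1}^j(Yn/X)^h .
\]

As $\nu$ determines $\nu'$, we always have $n\ll X^{1+\eta}$. Moreover $|\nu'|\asymp|\nu|$, and a given pair $(\nu,\nu')$ satisfies the second condition in \eqref{pair} for a proportion $O(Y/(X|\nu|))$ of the values $R'$. The average of $n$ over $R'$ is therefore $O(X^\eta Y)$. It follows that the average of \eqref{cov} is
\[
\ll X^{-1}(X^\eta Y)^{k+1}\le X^{-1/2}.\qedhere
\]
\end{proof}

\subsection{Clusters}

Let $\cA=\{m\in RJ:x_m(R)>0\}$. Let $C_j(R)$ be the number of tuples $(m_*,m_1,\dots,m_j)$ of distinct elements of $\cA$ such that $\{m_1,\dots,m_j\}$ is separated,
\[
|m_*-m_1|<\sigma R,\qquad\text{and}\qquad|m_*-m_i|\ge\sigma R/2\quad(i\ge2).
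\]

\begin{lem}\label{lemCl}
For $1\le j\le k$ and $R\in[X,2X]$ we have $\int C_j(R)\,\rho\,d\xi\ll X^{-\eta}$.
\end{lem}

\begin{proof}
The indicator of $m\in\cA$ is at most the function \eqref{xm} formed with a test function equal to one on $\operatorname{supp}g$. Apply Lemma \ref{lemRes} to this test function, with $p=j+1$ and all $R_i=R$. A resonant frequency has
\[
\nu_i=0\quad(i\ge2),\qquad\nu_*=-\nu_1,\qquad|\nu_1||m_1-m_*|\le Y .
\]
Hence the integral is
\[
\ll X^{-N}+X^{-2}\sum_{0<|m_1-m_*|<\sigma R}\Bigl(1+\frac Y{|m_1-m_*|}\Bigr)\ll\sigma+\frac{Y\log X}X.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmThin}]
Let $\cA'$ be the set of elements of $\cA$ at distance at least $\sigma R$ from all the others. Let $e_j$ be the elementary symmetric functions of $(x_m)_{m\in\cA'}$. Bonferroni's inequalities give
\[
\Bigl|\prod_{m\in\cA'}(1-x_m)-\sum_{j<k}(-1)^je_j\Bigr|\le e_k .
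\]
The product differs from $G$ by at most $C_1$.

Next, $0\le S_j-e_j\le C_j$. Indeed, every subset of $\cA'$ is separated. A separated subset of $\cA$ that is not contained in $\cA'$ has a further element $m_*\in\cA$ at distance less than $\sigma R$. If $m_1$ is its member closest to $m_*$, we obtain a tuple counted by $C_j$. Therefore
\begin{equation}\label{bonf}
\Bigl|G-\sum_{j<k}(-1)^jS_j\Bigr|\le S_k+2\sum_{j=1}^kC_j .
\end{equation}

The bounds in Lemmas \ref{lemVar} and \ref{lemCl} are summable along $X_i=e^{\sqrt i}$. For almost every $\xi$ with $\rho(\xi)>0$, we thus have $\langle C_j\rangle\to0$ and, by \eqref{main}, $\langle S_j\rangle\to\gamma^j/j!$ along this sequence. Then \eqref{bonf} gives
\[
\limsup|\langle G\rangle-e^{-\gamma}|\le2\gamma^k/k! .
\]
The function $G$ is bounded and does not depend on $X$, and $X_{i+1}/X_i\to1$. So the same bound holds as $X\to\infty$ through all values. Finally, $\langle G\rangle$ is the average over $E=R^2\in[X^2,4X^2]$, and summing over such intervals gives \eqref{thin}.
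\end{proof}

\section{The spectrum of a surface of revolution}\label{sec:rev}

\subsection{Quantization}

Let $e^ug_0$ be simple. For $m\ge1$, the eigenvalue equation is
\begin{equation}\label{SL}
-\psi''+m^2\psi=\lambda W\psi,\qquad\psi\in L^2(\R).
\end{equation}
For each $l\ge0$ there is exactly one eigenvalue $\lambda_{m,l}$ whose eigenfunction has $l$ zeros. For $c$ in the interval $I_u=(0,\max\sqrt W)$, define
\begin{equation}\label{AB}
A(c)=\frac1\pi\int_{W>c^2}\sqrt{W-c^2}\,ds,\qquad
B(c)=-\frac1{48\pi c}\,\frac d{dc}\int_{W>c^2}\frac{W''\,ds}{\sqrt{W-c^2}} .
\end{equation}

The two roots $s_\pm$ of $W=c^2$ are simple, so $W-c^2$ is $(s-s_-)(s_+-s)$ times a positive smooth function. The substitution $2s=s_++s_-+(s_+-s_-)\sin\vartheta$ shows that $A$ and $B$ are smooth in $c$ and along finite-dimensional affine families of $u$, with derivatives that are continuous in $u$. Since $A>0>A'$, we have $\alpha>0$.

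We use the Bohr--Sommerfeld rule with its first correction term \cite{HR,CdV2}, for one fixed $W$ at a time. Let $-c_l(\hbar)^2$ be the eigenvalue of $-\hbar^2d^2/ds^2-W$ whose eigenfunction has $l$ zeros, and let $J'\subset I_u$ be compact. The rule states that, as $\hbar\to0$,
\begin{equation}\label{BS}
A(c_l(\hbar))+\hbar^2B(c_l(\hbar))=\hbar(l+\tfrac12)+O(\hbar^4).
\end{equation}
This holds uniformly for the $l$ with $c_l(\hbar)\in J'$ or $\hbar(l+\frac12)\in A(J')$, and in the second case the eigenvalue exists.

\subsection{Verification of the hypotheses}

We treat Theorems \ref{thmC} and \ref{thmBT} together. In the first case put $f=A$, $I_f=(0,1)$, $B=0$ and $\kappa=0$. In the second put $f=u$ and $\kappa=\frac12$, with $A$ and $B$ as in \eqref{AB}. Write $dA(c)[\varphi]$ for the derivative of $A(c)$ with respect to $f$ in the direction $\varphi$.

\begin{prop}\label{propHyp}
Let $f$ be star-shaped in the first case and simple in the second.
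\begin{enumerate}
\item[(a)] The numbers $\lambda_{m,l}$ have density $D=\int_{I_f}\alpha\,dc$.
\item[(b)] Let $J\subset I_f$ be compact and $m\in RJ$. If $\lambda_{m,l}-R^2=O(1)$ or $l-\Phi_m(R)=O(1/R)$, then $\lambda_{m,l}$ is defined and
\[
\lambda_{m,l}-R^2=\frac{R\,(l-\Phi_m(R))}{\alpha(m/R)}+O(1/R).
\]
\item[(c)] The continuous linear functionals $\varphi\mapsto\partial_c^i\,dA(c)[\varphi]$, for $i\ge0$ and $c\in I_f$, are linearly independent.
\end{enumerate}
\end{prop}

\begin{proof}
(a) In the first case, $\int\alpha$ is the area of the sector bounded by the graph. In the second, integration by parts and Fubini's theorem give
\[
\int_{I_u}\alpha\,dc=\int_{I_u}A\,dc=\frac14\int_\R W\,ds=\frac{\operatorname{Area}}{8\pi}.
\]

(b) For $\lambda=R^2+O(1)$ we have
\begin{equation}\label{slope}
\partial_\lambda\Phi_m(\sqrt\lambda)=\alpha(m/R)/R+O(R^{-3}).
\end{equation}
In the first case $\Phi_m(\sqrt{\lambda_{m,l}})=l$, and the claim follows.

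In the second case, put $\hbar=\lambda^{-1/2}$. By \eqref{SL}, $\lambda=\lambda_{m,l}$ if and only if $c_l(\hbar)=m\hbar$. So if $\lambda_{m,l}=R^2+O(1)$, then \eqref{BS} gives $\Phi_m(\sqrt{\lambda_{m,l}})=l+O(R^{-3})$, and we conclude by \eqref{slope}. Conversely, suppose that $l-\Phi_m(R)=O(1/R)$. By \eqref{BS}, \eqref{slope} and $A'<0$, the continuous function $c_l(\hbar)-m\hbar$ changes sign as $\lambda$ runs through $[R^2-C,R^2+C]$, for a large constant $C$. Hence $\lambda_{m,l}=R^2+O(1)$.

(c) In the first case $dA(c)[\varphi]=\varphi(c)$, and the claim is clear. In the second,
\[
dA(c)[\varphi]=\frac1{2\pi}\int_{W>c^2}\frac{\varphi(\tanh s)\,W(s)}{\sqrt{W(s)-c^2}}\,ds .
\]
Suppose that a nontrivial finite linear relation holds, and let $c_1$ be the smallest node that occurs in it. Choose an open interval of $s$ on which $W$ is strictly increasing, exceeds $c_1^2$, and stays below $c^2$ for all the other nodes $c$. Test the relation with functions $\varphi$ supported in the corresponding interval of $z$. Only the terms with $c=c_1$ remain. Thus a nontrivial combination of the functions
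\[
y\mapsto\partial_c^i(y-c^2)^{-1/2}\big|_{c=c_1}
\]
vanishes on an interval. This is impossible, because the $i$th function is a combination of powers of $y-c_1^2$ whose lowest exponent is exactly $-\frac12-i$.
\end{proof}

\section{The Lorentz gas in a random potential}\label{sec:gas}

In this section $U=U_0+V_\omega$. A \emph{free path} is a solution of $\ddot q=-\nabla U(q)$ that ignores the scatterers. An \emph{entrance} is a time at which a free path crosses the boundary of a scatterer inwards. The term of \eqref{V} with index $(k,j)$ is called the \emph{bump} $(k,j)$.

\subsection{Consequences of Liouville's theorem}

Fix $T$ and an initial law with a bounded density of compact support. Let $N=N(t,h)$ be the number of entrances during $(t,t+h]$ of the free path that starts from $Z(t)$. In the next lemma, probabilities refer to the initial condition, and the bounds are uniform in $\omega$, in $t\le T$ and in small $r$.

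\begin{lem}\label{lemLiou}
\begin{enumerate}
\item[(i)] The expected number of collisions in $(t,t+h]$, for $h\le1$, is $O(h)$. So is the expected number of entrances of the free path from $Z(t)$ during any subinterval of $(t,t+1]$ of length $h$.
\item[(ii)] Let $c>0$ and let $h$ be small in terms of $c$. Then
\[
\E\bigl[N(N-1)\one_{\{|v(t)|\ge c\}}\bigr]=O(h^2).
\]
The probability that $|v(t)|\ge c$ and two collisions occur in $(t,t+h]$ is also $O(h^2)$.
\item[(iii)] The probability of visiting a given ball of radius $\delta\le1$ before time $T$ is $O(\delta^{d-1})$.
\item[(iv)] With probability $1-O(r^{1/4})$, the point $q(0)$ is at distance more than $r^2$ from the scatterers, and every inward crossing before time $T$ of a sphere $|q-y|=r+r^2$, with $y\in\ve\cP$, has normal speed at least $r^{1/4}$.
\end{enumerate}
\end{lem}

\begin{proof}
By conservation of energy, the paths stay in a fixed compact subset of phase space. Both the true flow and the free flow preserve Lebesgue measure, so their densities stay bounded. The expected number of crossings of a hypersurface in $q$-space during a time $h$ is therefore at most a constant times $h\int|v\cdot w|\,dS\,dv$. Here $w$ is the normal, and the integral is over the crossing states in question. In a bounded region, the scatterers have total area $O(\ve^{-d}r^{d-1})=O(1)$ and total volume $O(r)$. This proves (i), (iii) and (iv).

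For (ii), the speed stays above $c/2$ during the time $h$. The function $|q-y|^2$ is then convex along a free path near $y$, so a path cannot re-enter the scatterer it has just left.

Fix a starting point on the scatterer with centre $y$, and a speed. Let $q(u,e)$ be the free path with initial direction $e$. The map $ue\mapsto q(u,e)$ is bi-Lipschitz for $u\le h$. Hence the directions that lead to the scatterer with centre $y'\ne y$ have measure $O((r/|y-y'|)^{d-1})$. Since $\cP$ is uniformly discrete,
\[
\sum_{0<|y'-y|\le Ch}\Bigl(\frac r{|y-y'|}\Bigr)^{d-1}\ll r^{d-1}\ve^{-d}h=h .
\]
Inserting this in the flux bound proves both claims.
\end{proof}

\subsection{The effect of one bump}

\begin{lem}\label{lemKick}
Let $\delta=2^{-k}$. Suppose that a free path, with speed $|v|$ bounded above and below, passes within distance $d\delta$ of $\delta j$, in direction $e$. Let $\zeta\perp e$ be a unit vector. Just after this passage through the bump $(k,j)$, the derivative of $(q,v)$ with respect to $\omega_{k,j}$ in the direction $\zeta$ is
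\[
\bigl(O(a_k\delta),\ -a_k|v|^{-1}(\mathsf K\zeta+o(1))\bigr)\qquad(k\to\infty).
\]
Here $\mathsf K$ is an automorphism of $e^\perp$, bounded together with its inverse.
\end{lem}

\begin{proof}
The passage takes time $O(\delta)$. During it, the rescaled path $2^kq-j$ is within $O(\delta)$ of a line $y_0+\R e$, with $y_0\perp e$ and $|y_0|\le d$. The variational equation is
\[
\ddot Q=-\nabla^2U(q)\,Q-a_k\delta^{-1}\nabla(\zeta\cdot b)(2^kq-j),
\]
and $\nabla^2U$ is bounded. Integrating it gives the formula, with
\[
\mathsf K\zeta=\int_\R\nabla(\zeta\cdot b)(y_0+ue)\,du=H(y_0)\zeta+(\zeta\cdot y_0)\nabla H(y_0),
\]
where $H(y)=\int\chi((y+ue)/L)\,du$ for $y\in e^\perp$. As $L\to\infty$ we have $H(y_0)\gg L$ and $\nabla H(y_0)=O(1)$. This fixes the choice of $L$.
\end{proof}

Now choose $k=k(r)$ and $M$ by
\begin{equation}\label{scale}
\delta=2^{-k}\asymp(\log1/r)^{-6},\qquad M=\lceil\delta^{-1/3}\rceil .
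\end{equation}
Then $a_k=r^{o(1)}$. Call the bump $(k,j)$, and its coefficient, \emph{active} if some coordinate of $j$ is divisible by $M$. The centres of the active bumps lie on walls of spacing $M\delta\asymp\delta^{2/3}$.

To a state $z=(q,v)$ with $v\ne0$ we assign an active index $j(z)$, as follows. Take a coordinate in which $v$ is largest in modulus. Follow the ray $q+\R_{>0}v$ to the first wall orthogonal to this coordinate that it meets at distance at least $M\delta$ from $q$. Let $\delta j(z)$ be the centre on this wall that is nearest to the crossing point. Ties are broken by a fixed rule.

For small $h$, let $\beta_h:\R\to[0,1]$ be smooth, supported in $(h^2,h)$ and equal to one on $[2h^2,h-h^2]$.

\begin{lem}\label{lemRate}
Let $z=(q,v)$ range over a compact set on which $v\ne0$, and let $\phi\in C(\Sph)$. Fix all coefficients except $\omega_{k,j(z)}$. For the free path that starts from $z$ at time zero,
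\[
\E\sum_{\text{\rm entrances }u}\beta_h(u)\,\phi(w)=h\int_{\Sph}\phi(w)(v\cdot w)_-\,dw+O(h^2)+o(1).
\]
On the left, $w$ is the normal at the entrance. The term $o(1)$ tends to zero as $r\to0$ with $h$ fixed, uniformly in $z$ and in the fixed coefficients.
\end{lem}

\begin{proof}
Write $\omega'=\omega_{k,j(z)}$, and let $q(u,\omega')$ be the free path. It reaches the bump in time $O(\delta^{2/3})$. By then it has left the ray by only $O(\delta^{4/3})=o(\delta)$, so Lemma \ref{lemKick} applies. The path does not return to the bump before time $h$. For $h^2\le u\le h$ and unit vectors $\zeta\perp v$, it follows that
\[
\partial_\zeta q=-\frac{a_ku}{|v|}\bigl(\mathsf K\zeta+O(h)+o(1)\bigr),\qquad\partial_uq=v+O(h).
\]
Thus $(u,\omega')\mapsto q\in\R^d$ is a submersion, with least singular value $\gg a_kh^2$. Each of its derivatives is bounded uniformly in $k$.

Let $p$ be the density of the image, under this map, of $\beta_h(u)\,du$ times the law of $\omega'$. It has bounded support, and $\int p=h+O(h^2)$. Repeated integration by parts gives $|\widehat p(\varkappa)|\ll_ha_k^{-C}(1+|\varkappa|)^{-d-2}$, with $C$ depending only on $d$. Hence the Lipschitz constant of $p$ is $O_h(a_k^{-C})=r^{-o(1)}$.

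By the coarea formula, the expectation in the lemma equals
\[
\int_{\Sph}\phi(w)\bigl((v\cdot w)_-+O(h)\bigr)\,r^{d-1}\sum_{y\in\ve\cP}p(y+rw)\,dw .
\]
Divide space into cubes of side $\ve^{1/2}$. On each cube $p$ is constant up to $o(1)$, and the number of points of $\ve\cP$ is $(1+o(1))\ve^{-d}$ times the volume. Since $r^{d-1}=\ve^d$, we obtain $r^{d-1}\sum_yp(y+rw)=\int p+o(1)$.
\end{proof}

\subsection{Paths do not retrace themselves}

We first record three facts about the free flow of any $U\in C_b^\infty$.

The orbits that reach $v=0$ form a null set, since they are swept out by $d+1<2d$ parameters. Almost every orbit has infinite length in $q$-space, because almost every bounded orbit is recurrent. Hence the collision times of the Boltzmann process are almost surely finite.

Finally, suppose that two compact arcs of free paths, with the same energy and nonzero speed, have infinitely many common points in $q$-space. They are then tangent at a limit point, where their velocities are equal or opposite. So they lie on the same orbit, up to time reversal. If this happens at two different times along one orbit, then the orbit is periodic or reaches $v=0$.

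\begin{lem}\label{lemPer}
For almost every $\omega$, the periodic orbits of $U_0+V_\omega$ form a null set.
\end{lem}

\begin{proof}
By Fubini's theorem it suffices to show, for each fixed $z$, that almost surely the free orbit $Z(\cdot)$ of $z$ is not a periodic orbit with nonvanishing speed.

Suppose that it is one, with least period $T_0$. Its projection to $q$-space has finitely many self-intersections. Choose a point that is visited at only one time in $[0,T_0]$. For large $k$, choose a bump $(k,j)$ whose centre is nearest to this point. By Lemma \ref{lemKick}, varying $\omega_{k,j}$ produces a variation of the orbit that is not parallel to the flow, and this property persists up to time $T_0$. So the map $(t,\omega_{k,j})\mapsto Z(t)-z$ has a zero at which its rank is at least two.

Now fix $(k,j)$ and all the other coefficients. The zeros of rank at least two lie in countably many submanifolds of $\R\times\R^d$ of dimension $d-1$. They project to a null set of values of $\omega_{k,j}$. A countable union over $(k,j)$ completes the proof.
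\end{proof}

Given $\Theta=\Theta_n$, let $(q^\Theta,v^\Theta)$ be the path that follows the free flow and is reflected with normal $w_i$ at the times $t_1,\dots,t_n$ only.

\begin{lem}\label{lemTrace}
Suppose that the periodic orbits of $U$ form a null set. Let $\Theta=\Theta_n$ come from the Boltzmann process with an absolutely continuous initial law. Almost surely, $v^\Theta$ never vanishes, and $q^\Theta(t)\notin q^\Theta([0,t))$ for all but countably many $t$.
\end{lem}

\begin{proof}
The flow and the reflections preserve Lebesgue measure, so the state after each jump has an absolutely continuous law. Almost surely, each flight therefore lies on an orbit that is not periodic and never stops. Such a flight has countably many self-intersections.

Suppose that a later flight lies on the orbit of an earlier one, up to time reversal. Its initial velocity is then, up to sign, a velocity with which that orbit passes through the point of the jump. There are countably many of these, and the conditional law of the new velocity has no atoms. So this has probability zero, and any two flights have countably many common points.
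\end{proof}

\section{Proof of the limit theorems}\label{sec:proofs}

\subsection{Proofs for Section \ref{sec:lattice}}

\begin{proof}[Proof of Theorems \ref{thmC} and \ref{thmBT}]
Fix $k$, a test function $g$ as in Section \ref{sec:thin}, and a compact interval $J$. Let $\mathcal U$ be the open set of star-shaped, respectively simple, functions $f$ with $J\subset I_f$. Let $\mathcal U_K\subset\mathcal U$ consist of those $f$ for which the $2k$ functionals
\[
dA[c_1],\quad\dots,\quad dA[c_1,\dots,c_{2k}]
\]
are linearly independent on the span of $\varphi_1,\dots,\varphi_K$, for all $(c_i)\in J^{2k}$. This set is open.

The divided differences span the same space as the values and derivatives of $dA$ at the nodes, counted with multiplicity. By Proposition \ref{propHyp}(c), they are independent on $C^\infty$. The span of the $\varphi_j$ is dense and $J^{2k}$ is compact, so $\mathcal U=\bigcup_K\mathcal U_K$.

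Condition on $(\xi_j)_{j>K}$, and let $O$ be the open set of $(\xi_1,\dots,\xi_K)$ for which $f\in\mathcal U_K$. This is a $2k$-nondegenerate family, and the conditional law is absolutely continuous. By Theorem \ref{thmThin}, the bound \eqref{thin} holds almost surely on $\{f\in\mathcal U_K\}$. Take the union over $K$, and then the intersection over $k$. We find that, almost surely on $\{f\in\mathcal U\}$,
\begin{equation}\label{limG}
\frac1X\int_0^XG(\sqrt E)\,dE\to\exp\Bigl(-D_J\int g\Bigr).
\end{equation}
This holds simultaneously for all $J\subset I_f$ with rational endpoints and all $g$ in a given countable family.

Fix such an $f$. By Proposition \ref{propHyp}(b), $G(\sqrt E)$ differs from
\[
\prod_{m\in\sqrt EJ}\ \prod_l\bigl(1-g(\lambda_{m,l}-E)\bigr)
\]
by $o(1)$ times the number of $\lambda_{m,l}$ within a bounded distance of $E$. The average of this number is bounded, by (a).

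Also by (b), the $\lambda_{m,l}$ with $m/\sqrt{\lambda_{m,l}}\in J$ correspond to the lattice points in a sector, and so have density $D_J$. The others have density $D-D_J$. Including them in the product changes its average by at most $(D-D_J)\int g+o(1)$. Letting $J$ increase to $I_f$ in \eqref{limG}, we obtain
\[
\frac1X\int_0^X\prod_{m,l}\bigl(1-g(\lambda_{m,l}-E)\bigr)\,dE\to\exp\Bigl(-D\int g\Bigr).
\]
By (a), this extends from a suitable countable family to all $g\in C_c(\R)$ with $0\le g\le1$. The limit is the generating functional of the Poisson process of intensity $D$, which proves convergence in law.
\end{proof}

\subsection{Proofs for Section \ref{sec:lorentz}}

We first average over the active coefficients, and then remove the average. Fix an initial law with a bounded density of compact support.

\begin{prop}\label{propAv}
Fix $\omega$ such that the periodic orbits of $U=U_0+V_\omega$ form a null set. For each $r$, replace the active coefficients by independent copies. Then for every $n$, the law of $\Theta_n$, averaged over these copies, converges to its law under the Boltzmann process for $U$.
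\end{prop}

\begin{proof}
The modified potential tends to $U$ in $C_b^\infty$, uniformly in the copies. So up to time $t_{n+1}$, on bounded time intervals, the true path differs from $(q^\Theta,v^\Theta)$ by $o(1)$, where $\Theta=\Theta_n$.

We use induction on $n$, the case $n=0$ being trivial. Assume the claim for $n$, and put $t_0=0$. Pass to a subsequence along which $(\Theta_n,t_{n+1},w_{n+1})$ converges in law to a triple $(\Theta,\tau,w)$, with $\tau\in[t_n,\infty]$. We have to identify the conditional law of $(\tau,w)$ given $\Theta$.

First, $\tau>t_n$ almost surely. For $n=0$ this follows from Lemma \ref{lemLiou}(i). For $n\ge1$, cover $[0,T]$ by $O(1/h)$ overlapping intervals of length $2h$. Lemma \ref{lemLiou}(ii) shows that the event
\[
t_n\le T,\qquad|v(t_n)|\ge c,\qquad t_{n+1}-t_n\le h
\]
has probability $O(h)$. The speed at $t_n$ is almost surely nonzero in the limit, so the claim follows.

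Let $\phi\in C(\Sph)$, and let $\psi(\Theta,t)$ be continuous with compact support in $\{t>t_n,\ v^\Theta(t)\ne0\}$. Write
\[
\Gamma(v)=\int_{\Sph}\phi(w)(v\cdot w)_-\,dw,\qquad\Psi_t=\psi(\Theta_n,t)\one_{\{t_{n+1}>t\}} .
\]
The variable $\Psi_t$ is determined by the path up to time $t$. We claim that, for small fixed $h$ and almost every $t$,
\begin{equation}\label{step}
\E\bigl[\Psi_t\,\one_{\{t_{n+1}\le t+h\}}\phi(w_{n+1})\bigr]=h\,\E\bigl[\Psi_t\,\Gamma(v(t))\bigr]+O(h^2)+o(1).
\end{equation}

Up to its next collision, the true path agrees with the free path from $Z(t)$. By Lemma \ref{lemLiou}(i) and (ii), the left side of \eqref{step} therefore equals
\begin{equation}\label{ghost}
\E\Bigl[\Psi_t\sum_{\text{entrances }t+u}\beta_h(u)\phi(w)\Bigr]+O(h^2).
\end{equation}

Let $F_j$ be the event that $j(Z(t))=j$ and that the path avoids the support of the bump $(k,j)$ during $[0,t]$. Neither this event nor the path up to time $t$ on it depends on $\omega_{k,j}$. On $F_j$ we may thus condition on everything except $\omega_{k,j}$, and apply Lemma \ref{lemRate}. This gives \eqref{step}, provided that the complement of $\bigcup_jF_j$ contributes $o(1)$.

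To check this, consider a limit value of $\Theta$ with $t>t_n$, $v^\Theta(t)\ne0$ and $q^\Theta(t)\notin q^\Theta([0,t))$. Choose a small $s>0$. For nearby values of $\Theta_n$, the path during $[0,t-s]$ stays a fixed distance away from $q(t)$. During $[t-s,t]$ it lies behind the hyperplane through $q(t)$ orthogonal to $v(t)$. The selected bump lies ahead of this hyperplane, within distance $o(1)$ of $q(t)$. So one of the events $F_j$ occurs when $r$ is small.

By the induction hypothesis and Lemma \ref{lemTrace}, for almost every $t$ the probability that $\Psi_t\ne0$ and no $F_j$ occurs tends to zero. Its contribution to \eqref{ghost} tends to zero as well, by the Cauchy--Schwarz inequality and Lemma \ref{lemLiou}(i) and (ii). This proves \eqref{step}.

Integrate \eqref{step} over $t$, and let $r\to0$ along the subsequence. Then divide by $h$ and let $h\to0$. The result is
\[
\E\bigl[\psi(\Theta,\tau)\phi(w)\bigr]=\E\int_{t_n}^\tau\psi(\Theta,t)\,\Gamma(v^\Theta(t))\,dt .
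\]
Since $v^\Theta$ almost surely never vanishes, this says that on $t>t_n$,
\[
\mathbb P(\tau\in dt,\ w\in dw\mid\Theta)=\mathbb P(\tau>t\mid\Theta)\,(v^\Theta(t)\cdot w)_-\,dw\,dt .
\]
Together with $\tau>t_n$, this equation determines the conditional law, and it is that of the Boltzmann process.
\end{proof}

Let $\psi$ now be a continuous function of $\Theta_n$ with compact support, and choose $T$ so that $t_n\le T-1$ on the support. Let $\mathcal G_r(\omega)$ be the expectation of $\psi(\Theta_n)$ over the initial condition alone. Let $\overline{\mathcal G}_r(\omega)$ be its average over the active coefficients.

\begin{lem}\label{lemConc}
For each $\eta>0$ there is $c>0$ such that, for small $r$,
\[
\mathbb P\bigl(|\mathcal G_r-\overline{\mathcal G}_r|>\eta\bigr)\le2\exp\bigl(-c\log^2(1/r)\bigr).
\]
\end{lem}

\begin{proof}
We use McDiarmid's inequality \cite{McD}. If a function of independent variables changes by at most $c_j$ when the $j$th variable is changed, then it differs from its mean by more than $\eta$ with probability at most $2\exp(-2\eta^2/\sum c_j^2)$.

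Only $O(\delta^{-d}/M)$ active bumps can be reached by time $T$. Changing one coefficient affects only the paths that visit its bump. By Lemma \ref{lemLiou}(iii), we may take $c_j=O(\delta^{d-1})$. In view of \eqref{scale},
\[
\sum c_j^2\ll\delta^{d-2}/M\ll\delta^{1/3}\ll\log^{-2}(1/r).\qedhere
\]
\end{proof}

\begin{lem}\label{lemCont}
Put $n'=2n+6$. Then $\mathcal G_r(\omega)-\mathcal G_{r'}(\omega)\to0$ as $r\to0$, uniformly in $\omega$ and in $|r'-r|\le r^{n'}$.
\end{lem}

\begin{proof}
In the accessible region, passing from $r$ to $r'$ changes the centres and radii of the scatterers by $O(r^{n'-1})$.

Consider an initial condition as in Lemma \ref{lemLiou}(iv). When its path enters a shell $r<|q-y|<r+r^2$, the normal speed is at least $r^{1/4}$. The normal acceleration is $O(1/r)$. So the path crosses the shell in time $O(r^{7/4})$, hits the scatterer with normal speed at least $r^{1/4}/2$, and leaves the shell in the same way. At all other times it stays at distance at least $r^2$ from the scatterers.

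Compare this path with the path for the parameter $r'$. A free flight multiplies their discrepancy by $O(1)$. At a collision, a discrepancy $\Delta\le r^3$ changes the collision time by $O(r^{-1/4}\Delta)$, and the normal and the outgoing velocity by $O(r^{-5/4}\Delta)$. Up to the $n$th collision or time $T$, whichever comes first, the discrepancy is therefore $O(r^{n'-1-2n})=O(r^5)$, and the two paths hit the same scatterers. The lemma follows, since $\psi$ is uniformly continuous and the excluded initial conditions have probability $O(r^{1/4})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmL}]
Put $r_i=i^{-1/n'}$, so that $r_i-r_{i+1}\le r_i^{n'}$. The bound in Lemma \ref{lemConc} is summable along this sequence. Hence $\mathcal G_{r_i}-\overline{\mathcal G}_{r_i}\to0$ almost surely. By Lemma \ref{lemPer} and Proposition \ref{propAv}, $\overline{\mathcal G}_r$ tends almost surely to the expectation of $\psi(\Theta_n)$ under the Boltzmann process. By Lemma \ref{lemCont}, so does $\mathcal G_r$, as $r\to0$ through all values.

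Apply this to every $n$, to a countable dense family of functions $\psi$, and to a countable family of initial densities that is dense in $L^1$ among probability densities. On one set of $\omega$ of full measure, we obtain vague convergence of the law of $\Theta_n$, for every $n$ and every absolutely continuous initial law. The limit is a probability measure, so the convergence is weak.

The Boltzmann process has finitely many jumps in bounded time, and almost surely none at a given time $t$. Thus the law of $Z(t)$ converges as well. Its jump rate is $\operatorname{vol}(\mathrm B^{d-1})|v|$, where $\mathrm B^{d-1}$ is the unit ball of $\R^{d-1}$. The length of a free flight is therefore exponential, with parameter $\operatorname{vol}(\mathrm B^{d-1})$.
\end{proof}

\end{document}
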